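\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Example}[Th]{Example}
\numberwithin{equation}{section}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\HD}{\mathrm{HD}}
\newcommand{\BD}{\mathrm{BD}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Branching Random Walks on Non-Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the trace of a transient branching random walk on an arbitrary finitely generated non-amenable group. The step distribution is symmetric and finitely supported, and the mean offspring $\lambda$ lies in $(1,R]$, where $R$ is the radius of convergence of the Green function $G$. We prove that the growth rate of the trace exists and equals the growth rate $\omega(\lambda)$ of the Green function. The end boundary of the trace has Hausdorff and box-counting dimension proportional to $\omega(\lambda)$. The function $\omega$ is continuous up to and including $R$, and $\omega(R)$ is at most half the growth rate of the group. Previously, the growth formula and the continuity at $R$ were known for free products and, more generally, for relatively hyperbolic groups.

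Near $R$ we show that $\omega(R)-\omega(\lambda)\geq c\,(G(R)-G(\lambda))$ on every group, and that this is the correct order on relatively hyperbolic groups with small parabolic subgroups. The method also proves the conjectured bound $CR^{-n}n^{-3/2}$ for the return probabilities on all non-amenable groups and transitive graphs.
\end{abstract}

\maketitle

\section{Introduction}

In a branching random walk (BRW) on a finitely generated group $\Gamma$, every particle is replaced at each time step by a random number of children, $\lambda>1$ on average, and every child takes one step of a given random walk. If $\Gamma$ is non-amenable, the radius of convergence $R$ of the Green function exceeds $1$, and there are two phases. For $\lambda>R$ the particles visit all of $\Gamma$. For $\lambda\leq R$ each vertex is visited only finitely often, and the visited vertices and edges form a proper random subgraph, the \emph{trace}. Benjamini and M\"uller \cite{BM} showed that the trace grows exponentially, and Hutchcroft \cite{Hut} showed that it has infinitely many ends. In this article we determine its growth rate and the dimension of its space of ends, without any geometric assumption on $\Gamma$.

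Our starting point is the work of Candellero, Gilch and M\"uller \cite{CGM}, which extended results of Hueter and Lalley \cite{HL} from trees to free products of groups. It gives a formula for the Hausdorff dimension of the set of ends at which the BRW accumulates. Its main theorem \cite[Theorem 3.10]{CGM} states that this dimension is discontinuous only at $\lambda=R$, that it is at most half the dimension of the whole boundary for $\lambda\le R$, and that it has critical exponent $1/2$ or $1$ at $R$.

Later work replaced the free product structure by hyperbolicity. The relevant quantity is the exponential growth rate $\omega(\lambda)$ of the sum of the Green function over balls. Sidoravicius, Wang and Xiang \cite{SWX} proved that on hyperbolic groups $\omega(\lambda)$ is the upper growth rate of the trace, that it gives the dimension of the limit set for $\lambda<R$, and that it has critical exponent $1/2$. Dussaule, Wang and Yang \cite{DWY} obtained the growth rate, the dimension and the continuity of $\omega$ on $[1,R]$ for all relatively hyperbolic groups. They also repaired a gap in the proof of the dimension formula of \cite{CGM}, and they left the critical exponent open. Both papers rely on Ancona's inequalities, which say that the Green function is almost multiplicative along geodesics and which fail on general groups. For general groups $\omega$ was known to be continuous below $R$; continuity at $R$ is singled out as a difficult problem in \cite[Section 2.2]{DWY2}.

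We remove the hyperbolicity assumption. On every non-amenable group and for every $\lambda\in(1,R]$, the growth rate of the trace exists as a limit and equals $\omega(\lambda)$, and the Hausdorff and box-counting dimensions of the end boundary of the trace are given by the same number, see Theorem \ref{thm:dim}. Only a first moment of the offspring distribution is needed. The function $\omega$ is continuous on $[1,R]$ and $\omega(R)$ is at most half the growth rate of $\Gamma$, see Theorem \ref{thm:omega}. Thus the phase transition found in \cite{HL,CGM} takes place on all non-amenable groups, including one-ended groups without any natural boundary.

Theorem \ref{thm:omega} also bounds $\omega(R)-\omega(\lambda)$ from below by the corresponding increment of the Green function. Theorem \ref{thm:relhyp} gives the matching upper bound for relatively hyperbolic groups with small parabolic subgroups. It shows in particular that the exponent $2/3$ occurs on a free product, so that the list of exponents in \cite{CGM} is incomplete. We do not obtain an upper bound on $\omega(R)-\omega(\lambda)$ that is valid for all groups.

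The same tools give a result on the underlying random walk. A folklore conjecture says that the return probabilities on a transient transitive graph are $O(R^{-n}n^{-3/2})$. Tang \cite{Tang} proved this for graphs with a closed, transitive, amenable and non-unimodular group of automorphisms. Theorem \ref{thm:return} settles the conjecture.

Two inequalities replace those of Ancona. The first is a Hardy inequality, which bounds the time that a path from $x$ to $y$ spends at points where the Green functions with poles $x$ and $y$ have different gradients. We obtain it from a concave function of two superharmonic functions, as in the supersolution construction of \cite{DFP,KPP}. The observation that non-amenability forces superharmonic functions to differ from their translates goes back to Guivarc'h \cite{Gui}. The second inequality compares the length of a path with the length of its loop erasure, and it yields an estimate for the probability that two BRWs meet.

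The paper is organized as follows. Section \ref{sec:brw} fixes the notation. Section \ref{sec:results} contains the results and some examples, and Section \ref{sec:proofs} contains the proofs.

\section{Branching Random Walks on Groups}\label{sec:brw}

\subsection{Groups and Random Walks}
Throughout, $\Gamma$ is a finitely generated non-amenable group with identity $e$. We fix any word length $|\cdot|$ and put
$$
B_n:=\{x\in\Gamma : |x|\leq n\},\qquad v:=\lim_{n\to\infty}\tfrac1n\log|B_n|.
$$
Let $\mu$ be a symmetric probability measure whose support $\Sigma$ is finite and generates $\Gamma$. We write $L:=\max_{s\in\Sigma}|s|$ and $\mu_*:=\min_{s\in\Sigma}\mu(s)$. The random walk $(X_n)$ starts at $e$ and has $n$-step transition probabilities $p^{(n)}(x,y)=\mu^{*n}(x^{-1}y)$. Its transition operator $P$ has norm $\rho<1$ on $\ell^2(\Gamma)$, by Kesten's theorem, and $R:=1/\rho$.

For a finitely supported $f\geq0$ on $\Gamma$, let $\|f\|$ be the norm of left convolution by $f$ on $\ell^2(\Gamma)$. This norm is monotone in $f$ and submultiplicative under convolution, and $\|\mu\|=\rho$.

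\subsection{Generating Functions}
The \emph{Green function} is
$$
G(x,y|\lambda):=\sum_{n\geq0}p^{(n)}(x,y)\lambda^n,\qquad G(\lambda):=G(e,e|\lambda).
$$
It is symmetric in $x,y$, and $g:=G(R)$ is finite \cite[Theorem 7.8]{Woess}. We write $G(x,y)$ when $\lambda$ is fixed. A \emph{path} is a finite sequence $\gamma=(x_0,\dots,x_n)$ with steps in $\Sigma$. Its \emph{weight} is $w(\gamma):=\prod_{i=1}^n\lambda\mu(x_{i-1}^{-1}x_i)$, so that $G(x,y)$ is the total weight of the paths from $x$ to $y$.

Let $1\leq\lambda\leq R$. Cutting a path at its first visit to $m$ gives
\begin{equation}\label{eq:triangle}
G(x,m)G(m,y)\leq g\,G(x,y).
\end{equation}
A function $f>0$ is \emph{superharmonic} if $\lambda Pf\leq f$; the functions $G(\cdot,y)$ are examples. Every superharmonic $f$ satisfies
\begin{equation}\label{eq:harnack}
\mu_*\leq f(xs)/f(x)\leq1/\mu_*\qquad(x\in\Gamma,\ s\in\Sigma)
\end{equation}
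and, by a telescoping sum,
\begin{equation}\label{eq:riesz}
\sum_mG(x,m)\,(f-\lambda Pf)(m)\leq f(x).
\end{equation}
For $\lambda<R$ the Green function is the kernel of the positive definite operator $(1-\lambda P)^{-1}$. We set
$$
G_2(x,y):=\sum_mG(x,m)G(m,y),\quad I:=G_2(e,e),\quad J:=\sum_{x,y}G(e,x)G(x,y)G(y,e).
$$
Differentiating the resolvent yields
\begin{equation}\label{eq:deriv}
\frac{d}{d\lambda}\bigl(\lambda G(x,y)\bigr)=G_2(x,y),\qquad \frac{d}{d\lambda}(\lambda^2I)=2\lambda J.
\end{equation}
The Cauchy--Schwarz inequality and superharmonicity give
\begin{equation}\label{eq:G2}
G_2(x,y)\leq I,\qquad \sum_s\mu(s)G_2(m,ms)\leq I/\lambda.
\end{equation}

Finally, for $0<\lambda\leq R$ we define
$$
H_n(\lambda):=\sum_{x\in B_n}G(e,x|\lambda),\qquad \omega(\lambda):=\limsup_{n\to\infty}\tfrac1n\log H_n(\lambda)\in[0,v],
$$
$$
\chi(\lambda,t):=\sum_{x\in\Gamma}G(e,x|\lambda)\,e^{-t|x|}.
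$$
For $\lambda\geq1$ the last series converges if $t>\omega(\lambda)$ and diverges if $t<\omega(\lambda)$.

\subsection{Branching Random Walks}
Let $\nu$ be a probability measure on $\{1,2,\dots\}$ with finite mean $\lambda>1$. The particles of the BRW are the vertices of a Galton--Watson tree with offspring distribution $\nu$. The root sits at $e$, unless we say otherwise, and each child is displaced from its parent by an independent $\mu$-step. We denote the position of a particle $u$ by $S_u$. The positions of its ancestors form a path ending in $S_u$, the \emph{trail} of $u$. We count $u$ among its own descendants.

The expected number of particles with trail $\gamma$ is $w(\gamma)$. Hence the expected number of particles at $x$ is $G(e,x|\lambda)$, and for $\lambda\leq R$ every vertex is almost surely visited by finitely many particles. For $\lambda>R$ every vertex is almost surely visited \cite{BP,Mu}. The \emph{trace} $\Tr$ is the connected graph whose vertices are the visited points and whose edges join the position of a particle to the positions of its children.

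\subsection{Ends of the Trace, Box-Counting Dimension and Hausdorff Dimension}
Let $\partial\Tr$ be the set of ends of the graph $\Tr$. For distinct ends $\zeta,\zeta'$, let $c(\zeta,\zeta')$ be the largest $m\geq0$ such that both lie in the same component of $\Tr\setminus B_{m-1}$, where $B_{-1}=\emptyset$. We fix $\alpha\in(0,1)$ and use the ultrametric
$$
d(\zeta,\zeta'):=\alpha^{c(\zeta,\zeta')}.
$$
This is the metric of \cite{CGM}, applied to the trace in place of the Cayley graph. The closed balls of radius $\alpha^m$ correspond to the infinite components of $\Tr\setminus B_{m-1}$. If $N_m$ is their number, the lower and upper box-counting dimensions $\underline{\BD}$ and $\overline{\BD}$ of $\partial\Tr$ are the lower and upper limits of $\log N_m/(m\log(1/\alpha))$. We write $\BD$ if they agree. The Hausdorff dimension satisfies $\HD\leq\underline{\BD}$.

\section{Results}\label{sec:results}

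\subsection{Main Results}
Our first theorem describes the size of the trace in the whole transient phase.

\begin{Th}\label{thm:dim}
Let $\lambda\in(1,R]$. Then, almost surely,
$$
\lim_{n\to\infty}\frac1n\log|\Tr\cap B_n|=\omega(\lambda)
\quad\text{and}\quad
\BD(\partial\Tr)=\HD(\partial\Tr)=\frac{\omega(\lambda)}{\log(1/\alpha)}.
$$
\end{Th}

The second theorem describes the dependence on $\lambda$.

\begin{Th}\label{thm:omega}
The function $\omega$ has the following properties:
\begin{enumerate}
\item It is continuous and strictly increasing on $[1,R]$, and $\omega(1)=0$.
\item $\omega(R)\leq v/2$.
\item For $1<\lambda<\lambda'\leq R$,
$$
\omega(\lambda')-\omega(\lambda)\geq\frac{\mu_*^2(\lambda-1)}{2LR}\,\bigl(G(\lambda')-G(\lambda)\bigr).
$$
\end{enumerate}
\end{Th}

Since the trace contains all of $\Gamma$ for $\lambda>R$, we obtain:

\begin{Cor}
As a function of $\lambda\in(1,\infty)$, the growth rate of the trace has exactly one discontinuity. It is located at $R$, where the function is continuous from the left and jumps from $\omega(R)\leq v/2$ to $v$.
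\end{Cor}

\begin{Rem}\label{rem:ends}
Suppose that $\Gamma$ has infinitely many ends, and let $\Lambda$ be the set of ends of $\Gamma$ at which the BRW accumulates. Then $\HD(\Lambda)=\omega(\lambda)/\log(1/\alpha)$ for $\lambda\leq R$, by \cite[Theorem 1.4]{DWY}. So $\Lambda$ and $\partial\Tr$ have the same dimension, and all our statements about $\omega$ apply to the function $\Phi(\lambda)=\HD(\Lambda)$ studied in \cite{CGM}. The constant $1/2$ in (2) is attained by simple random walk on a free group \cite{HL}.
\end{Rem}

\subsection{Return Probabilities}

\begin{Th}\label{thm:return}
There is a constant $C$ such that, for $1\leq\lambda<R$, $n\geq1$ and $x,y\in\Gamma$,
$$
G'(\lambda)\leq\frac{C}{\sqrt{R-\lambda}}\qquad\text{and}\qquad p^{(n)}(x,y)\leq C\rho^nn^{-3/2}.
$$
The same holds for simple random walk on every connected, locally finite, transitive graph with spectral radius $\rho<1$.
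\end{Th}

\begin{Rem}
The exponent $3/2$ is attained on all non-elementary hyperbolic groups \cite{Gou}. For transient transitive graphs with $\rho=1$ the bound $Cn^{-3/2}$ is classical \cite[Sections 5 and 14]{Woess}. Thus the conjecture stated in \cite{Tang} holds for all transient transitive graphs.
\end{Rem}

\subsection{Free Products and Relatively Hyperbolic Groups}
For a large class of groups, Theorem \ref{thm:omega} (3) gives the correct order at $R$. We write $\asymp$ for equality up to positive constant factors.

\begin{Th}\label{thm:relhyp}
Let $\Gamma$ be non-elementary and hyperbolic relative to subgroups $P_1,\dots,P_N$ with $\limsup_n\frac1n\log|P_i\cap B_n|<\omega(R)$ for all $i$. Then
$$
\omega(R)-\omega(\lambda)\asymp G(R)-G(\lambda)\qquad\text{as }\lambda\uparrow R.
$$
In particular, $c(R-\lambda)\leq\omega(R)-\omega(\lambda)\leq C\sqrt{R-\lambda}$ near $R$.
\end{Th}

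The hypothesis holds for every $\mu$ if the $P_i$ have subexponential growth. This covers free products of such groups and geometrically finite Kleinian groups. For hyperbolic groups a more precise asymptotic formula is proved in \cite{SWX}.

\begin{Example}
Dussaule, Peign\'e and Tapie \cite{DPT} constructed a symmetric, finitely supported random walk on $\Z^3\ast\Z^5$ with $p^{(n)}(e,e)\sim C\rho^nn^{-5/3}$. For this walk $G(R)-G(\lambda)\asymp(R-\lambda)^{2/3}$. By Theorem \ref{thm:relhyp} and Remark \ref{rem:ends}, $\Phi(R)-\Phi(\lambda)\asymp(R-\lambda)^{2/3}$. This is neither of the two behaviours in \cite[Theorem 3.10 (3)]{CGM}.
\end{Example}

\begin{Example}
The conclusion of Theorem \ref{thm:relhyp} does not extend to all groups. Let $\mu_0$ be lazy simple random walk on the free group $F_2$, with growth function $\omega_0$. On $F_2\times F_2$ take $\mu=\mu_0\otimes\mu_0$ and the sum of the two word lengths. The coefficients $\E e^{-t|X_k|}$ of the power series $\chi(\cdot,t)$ are the squares of those for $F_2$, and so is its radius of convergence. Hence $\omega(\lambda^2)=\omega_0(\lambda)$, and $\omega(R)-\omega(\lambda)\asymp\sqrt{R-\lambda}$ by \cite{HL}. On the other hand $p^{(n)}(e,e)\leq C\rho^nn^{-3}$, so that $G(R)-G(\lambda)\asymp R-\lambda$.
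\end{Example}

\section{Proofs}\label{sec:proofs}

We fix $\lambda_0\in(1,R)$. Constants $c,C>0$ may change from line to line. Unless stated otherwise, they depend only on $\Gamma$, $|\cdot|$, $\mu$ and $\lambda_0$, and are uniform in $\lambda\in[\lambda_0,R]$.

\subsection{A Hardy Inequality}
For $m,x,y\in\Gamma$ define
$$
W_m(x,y):=\sum_{s\in\Sigma}\mu(s)\left(\frac{G(ms,x)}{G(m,x)}-\frac{G(ms,y)}{G(m,y)}\right)^2.
$$
For simple random walk on a tree, $W_m(x,y)$ vanishes unless $m$ lies between $x$ and $y$. In general it serves as a substitute for this condition. Put $\theta(r):=r/(1+r)^2$.

\begin{Lemma}\label{lem:hardy}
For $1\leq\lambda\leq R$, $x,y\in\Gamma$ and $\beta>0$,
\begin{equation}\label{eq:hardy1}
\sum_mG(x,m)G(m,y)\,W_m(x,y)\,\theta\!\left(\beta\frac{G(m,x)}{G(m,y)}\right)\leq\frac{2}{\mu_*}G(x,y).
\end{equation}
Moreover,
\begin{equation}\label{eq:hardy2}
\sum_mG(x,m)G(m,y)\,W_m(x,y)\leq C\bigl(1+|x^{-1}y|\bigr)G(x,y).
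\end{equation}
\end{Lemma}

\begin{proof}
Let $a:=\beta G(\cdot,x)$, $b:=G(\cdot,y)$ and $f:=ab/(a+b)$. Fix $m$, write $a,b,f$ for the values at $m$, and write $a_s,b_s,f_s$ for the values at $ms$. We have the identities
$$
f=\frac{b^2a+a^2b}{(a+b)^2},\qquad
\frac{b^2a_s+a^2b_s}{(a+b)^2}-f_s=\frac{(a_sb-ab_s)^2}{(a+b)^2(a_s+b_s)}.
$$
Since $a\geq\lambda\sum_s\mu(s)a_s$ and $b\geq\lambda\sum_s\mu(s)b_s$, they imply, together with \eqref{eq:harnack},
$$
(f-\lambda Pf)(m)\geq\lambda\sum_s\mu(s)\frac{(a_sb-ab_s)^2}{(a+b)^2(a_s+b_s)}\geq\mu_*\frac{a^2b^2}{(a+b)^3}W_m(x,y).
$$
In particular $f$ is superharmonic. Multiply by $a+b$ and sum over $m$. By \eqref{eq:riesz} and $f\leq\min(a,b)$,
$$
\mu_*\sum_mab\,\theta(a/b)\,W_m(x,y)\leq\beta f(x)+f(y)\leq2\beta G(x,y).
$$
This is \eqref{eq:hardy1}.

By \eqref{eq:triangle}, $|\log(G(m,x)/G(m,y))|\leq T:=\log(g/G(x,y))$ for all $m$. By \eqref{eq:harnack}, $T\leq C(1+|x^{-1}y|)$. Now put $\beta=e^u$ and integrate \eqref{eq:hardy1} over $|u|\leq T+1$. For every $m$ the integral of the factor $\theta$ is at least $\int_{-1}^1\theta(e^u)\,du$, and \eqref{eq:hardy2} follows.
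\end{proof}

\subsection{Proof of Theorem \ref{thm:return}}
The key step is a lower bound for $J$. On hyperbolic groups the relation $J\asymp I^3$ is due to Gou\"ezel and Lalley \cite{GL,Gou}, who derive it from Ancona's inequalities.

\begin{Prop}\label{prop:J}
For $1<\lambda<R$ we have $J\geq\dfrac{\mu_*}{4g^2}\Bigl(1-\dfrac1\lambda\Bigr)I^3$.
\end{Prop}

\begin{proof}
Let $u_{xy}(m):=G(x,m)G(m,y)/G(x,y)$, which is at most $g$ by \eqref{eq:triangle}. Then
$$
u_{xe}u_{ye}=(u_{xe}+u_{ye})^2\,\theta(u_{xe}/u_{ye})\leq4g^2\,\theta(u_{xe}/u_{ye}).
$$
The ratio $u_{xe}/u_{ye}$ equals $\beta G(m,x)/G(m,y)$ with $\beta=G(y,e)/G(x,e)$. So \eqref{eq:hardy1} gives $\sum_mu_{xy}u_{xe}u_{ye}W_m(x,y)\leq8g^2/\mu_*$, that is,
$$
\sum_mG(m,e)^2G(m,x)^2G(m,y)^2\,W_m(x,y)\leq\frac{8g^2}{\mu_*}\,G(e,x)G(x,y)G(y,e).
$$
We sum this over $x$ and $y$. The right-hand side becomes $8g^2J/\mu_*$. On the left, for fixed $m$,
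\begin{align*}
\sum_{x,y}G(m,x)^2&G(m,y)^2W_m(x,y)\\
&=\sum_s\mu(s)\sum_{x,y}\bigl(G(ms,x)G(m,y)-G(ms,y)G(m,x)\bigr)^2\\
&=2\sum_s\mu(s)\bigl(I^2-G_2(m,ms)^2\bigr)\geq2I^2\Bigl(1-\frac1\lambda\Bigr),
\end{align*}
by \eqref{eq:G2}. The remaining sum $\sum_mG(m,e)^2$ equals $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:return}]
Let $Y:=\lambda^2I$. By \eqref{eq:deriv} and Proposition \ref{prop:J}, $Y'\geq cY^3$ on $[\lambda_0,R)$. Thus $(Y^{-2})'\leq-2c$. Since $Y^{-2}$ stays positive up to $R$, we get $Y^{-2}\geq2c(R-\lambda)$. By monotonicity in $\lambda$, it follows that for $1\leq\lambda<R$,
$$
G'(\lambda)\leq I=\sum_{n\geq0}(n+1)p^{(n)}(e,e)\lambda^n\leq C(R-\lambda)^{-1/2}.
$$
By the spectral theorem, $a_k:=R^{2k}p^{(2k)}(e,e)$ is non-increasing. Taking $\lambda=R(1-1/k)$ with $k$ large and keeping the even terms $n\leq2k$, we obtain $ck^2a_k\leq C\sqrt k$. This is the claim for $x=y$ and even $n$. The general case follows from
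$$
p^{(i+j)}(x,y)\leq\bigl(p^{(2i)}(e,e)\,p^{(2j)}(e,e)\bigr)^{1/2},\qquad |i-j|\leq1.
$$

For simple random walk on a transitive graph, replace the points $ms$ by the neighbours of $m$ and $\mu(s)$ by the inverse degree. The proofs of \eqref{eq:hardy1} and Proposition \ref{prop:J} use only that $P$ is symmetric, that $G(m,m)$ and $G_2(m,m)$ do not depend on $m$, and that $g<\infty$. The last fact holds in this setting too \cite[Theorem 7.8]{Woess}, so the argument applies unchanged.
\end{proof}

\subsection{Loop-Erased Paths}
In this subsection $1<\lambda<R$. For a finite set $A\subset\Gamma$, let $G_A$ be the matrix $(G(a,b))_{a,b\in A}$, and let $G^{A}(x,y)$ be the total weight of the paths from $x$ to $y$ that avoid $A$. Put
$$
\ell(A):=\sum_{y\in\Gamma}\bigl(G(y,y)-G^A(y,y)\bigr).
$$
This is the total weight of the closed paths, with arbitrary starting point, that visit $A$.

Write $\mathcal E(f):=\langle f,(1-\lambda P)f\rangle\geq0$ for $f\in\ell^2(\Gamma)$. For $y\in\Gamma$, let $g_y$ be the restriction of $G(\cdot,y)$ to $A$, and let
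$$
f_y:=\sum_{a\in A}(G_A^{-1}g_y)(a)\,G(\cdot,a).
$$
The function $G(\cdot,y)-f_y$ vanishes on $A$ and solves $(1-\lambda P)h=\delta_y$ outside $A$. The solution in $\ell^2$ is unique, so this function equals $G^A(\cdot,y)$. Consequently,
\begin{equation}\label{eq:schur}
G(y,y)-G^A(y,y)=f_y(y)=\langle g_y,G_A^{-1}g_y\rangle=\mathcal E(f_y).
\end{equation}
Summing over $y$ and using \eqref{eq:deriv} gives
\begin{equation}\label{eq:logdet}
\ell(A)=\operatorname{trace}\bigl(G_A^{-1}(G_2)_A\bigr)=\lambda\frac{d}{d\lambda}\log\det(\lambda G_A).
\end{equation}

\begin{Lemma}\label{lem:loops}
For every finite $A\subset\Gamma$ we have $\ell(A)\geq\frac12\mu_*^2(\lambda-1)\,I\,|A|$.
\end{Lemma}

\begin{proof}
Let $A^+:=A\cup A\Sigma$, and let $f_y$ be the functions associated with $A^+$. Put $F(m):=(\sum_yf_y(m)^2)^{1/2}$, which defines a function in $\ell^2(\Gamma)$. By \eqref{eq:schur},
$$
\ell(A^+)\geq\sum_y\mathcal E(f_y)-\mathcal E(F)=\lambda\sum_{m,s}\mu(s)\Bigl(F(m)F(ms)-\sum_yf_y(m)f_y(ms)\Bigr).
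$$
Every bracket is non-negative by the Cauchy--Schwarz inequality. Since $f_y=G(\cdot,y)$ on $A^+$, the bracket equals $I-G_2(m,ms)$ whenever $m\in A$. So \eqref{eq:G2} yields $\ell(A^+)\geq(\lambda-1)I|A|$.

Now take a closed path that visits $A^+$ but not $A$. At its first visit to $A^+$, insert a step to a neighbour in $A$ and a step back. This map is injective, its images visit $A$, and it multiplies weights by at least $\mu_*^2$. Hence $\ell(A^+)\leq(1+\mu_*^{-2})\ell(A)\leq2\mu_*^{-2}\ell(A)$.
\end{proof}

Let $|\mathrm{LE}(\gamma)|$ be the number of vertices of the chronological loop erasure of a path $\gamma$. For $\lambda\leq R$ define
$$
K(x,y):=\sum_{\gamma:\,x\to y}w(\gamma)\,|\mathrm{LE}(\gamma)|.
$$

\begin{Prop}\label{prop:LE}
For $1<\lambda<R$ and $x,y\in\Gamma$,
$$
G_2(x,y)\geq\tfrac12\mu_*^2(\lambda-1)\,I\,K(x,y).
$$
\end{Prop}

\begin{proof}
We use the standard formula for the weight of a loop erasure, see \cite[Chapter 9]{LL}. Let $\eta=(\eta_0,\dots,\eta_l)$ be a self-avoiding path from $x$ to $y$. A path with loop erasure $\eta$ arises in a unique way from $\eta$ by inserting, at each $\eta_j$, a closed path that avoids $\eta_0,\dots,\eta_{j-1}$. By \eqref{eq:schur} and the Schur complement formula, $\det G_{A\cup\{b\}}=G^A(b,b)\det G_A$ for $b\notin A$. So these paths have total weight $w(\eta)\det G_\eta$.

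Writing $w(\eta)=\lambda^lp(\eta)$, we obtain
$$
\lambda G(x,y)=\sum_\eta p(\eta)\det(\lambda G_\eta).
$$
All terms are power series in $\lambda$ with non-negative coefficients, so we may differentiate term by term. By \eqref{eq:deriv} and \eqref{eq:logdet},
$$
G_2(x,y)=\sum_\eta w(\eta)\det G_\eta\cdot\ell(\eta).
$$
Lemma \ref{lem:loops} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:omega}}
Continuity at $R$ will follow from a bound on $\chi$ that is uniform in $\lambda$. The next lemma plays the role of the geometric extension lemmas used for hyperbolic groups.

\begin{Lemma}\label{lem:ext}
Let $1<\lambda\leq R$. For all $x,y\in\Gamma$ there is $r\in\Sigma\cup\{e\}$ with
$$
W_x(e,xry)\geq\tfrac14\mu_*^3(\lambda^2-1)^2.
$$
\end{Lemma}

\begin{proof}
For $z\in\Gamma$ put $V_z(s):=G(s,z)/G(e,z)$. Then $W_x(e,xry)$ is the squared distance between $V_{x^{-1}}$ and $V_{ry}$ in $L^2(\mu)$. By superharmonicity and the symmetry of $\mu$,
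$$
\sum_s\mu(s)\bigl(V_y(s)+V_y(s^{-1})\bigr)\leq2/\lambda.
$$
Hence $V_y(s)V_y(s^{-1})\leq\lambda^{-2}$ for some $s\in\Sigma$. For this $s$,
$$
V_{sy}(s)=\frac{G(e,y)}{G(s^{-1},y)}=\frac1{V_y(s^{-1})}\geq\lambda^2V_y(s).
$$
Since $V_y(s)\geq\mu_*$, the distance between $V_{sy}$ and $V_y$ is at least $\mu_*^{3/2}(\lambda^2-1)$. One of the two is therefore at least half that far from $V_{x^{-1}}$.
\end{proof}

\begin{Prop}\label{prop:chi}
For $\lambda\in[\lambda_0,R]$ and $\omega(\lambda)<t\leq\omega(\lambda)+1$,
$$
\chi(\lambda,t)\leq\frac{C}{t-\omega(\lambda)}.
$$
\end{Prop}

\begin{proof}
For each pair $(x,y)$ choose $r$ by Lemma \ref{lem:ext} and put $z:=xry$. Then $|z|\leq|x|+|y|+L$, and $G(x,z)\geq\mu_*G(e,y)$ by \eqref{eq:harnack}. Each pair $(x,z)$ arises from at most $|\Sigma|+1$ pairs $(x,y)$. Since $0\leq t\leq v+1$, we conclude with \eqref{eq:hardy2} that
\begin{align*}
\chi^2&\leq C\sum_ze^{-t|z|}\sum_xG(e,x)G(x,z)W_x(e,z)\\
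&\leq C\sum_z(1+|z|)G(e,z)e^{-t|z|}=C\Bigl(\chi-\frac{\partial\chi}{\partial t}\Bigr).
\end{align*}
Equivalently, $\frac{\partial}{\partial t}(e^t/\chi)\geq e^t/C$. Integrating over $(\omega(\lambda),t)$ gives $1/\chi\geq(1-e^{\omega(\lambda)-t})/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:omega}]
The function $\log H_n(\lambda)$ is convex in $\log\lambda$. So $\omega$ is convex in $\log\lambda$, and hence continuous on $(0,R)$. For $\lambda<1$ we have $H_n(\lambda)\leq1/(1-\lambda)$, which gives $\omega(\lambda)=0$ and, by continuity, $\omega(1)=0$.

Let $\omega_-:=\lim_{\lambda\uparrow R}\omega(\lambda)$ and $\omega_-<t<\omega_-+1$. By Proposition \ref{prop:chi}, $\chi(\lambda,t)\leq C/(t-\omega_-)$ for all $\lambda<R$ close to $R$. Monotone convergence gives $\chi(R,t)<\infty$. Thus $\omega(R)\leq\omega_-$, and $\omega$ is continuous at $R$.

For $\lambda<R$, the Cauchy--Schwarz inequality gives $H_n(\lambda)^2\leq I|B_n|$, so that $\omega(\lambda)\leq v/2$. Part (2) follows by continuity.

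Every path from $e$ to $x$ has $|\mathrm{LE}(\gamma)|\geq|x|/L$. So Proposition \ref{prop:LE} and \eqref{eq:deriv} give
$$
\frac{d}{d\lambda}\log\bigl(\lambda G(e,x|\lambda)\bigr)\geq\frac{\mu_*^2(\lambda-1)}{2LR}\,|x|\,I,
$$
and $I\geq G'(\lambda)$. Let $\delta$ be the right-hand side in (3). Integrating from $\lambda$ to $\lambda'$, we find $G(e,x|\lambda)\leq R\,G(e,x|\lambda')e^{-\delta|x|}$. Hence $\chi(\lambda,t-\delta)<\infty$ for all $t>\omega(\lambda')$. This proves (3), and (3) implies strict monotonicity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dim}}
In this subsection $\lambda\in(1,R]$ is fixed, and constants may depend on it.

\subsubsection{Upper Bound for the Box-Counting Dimension}
We have $\E|\Tr\cap B_n|\leq H_n(\lambda)$. Markov's inequality and the Borel--Cantelli lemma give
\begin{equation}\label{eq:upper}
\limsup_{n\to\infty}\tfrac1n\log|\Tr\cap B_n|\leq\omega(\lambda)\quad\text{almost surely.}
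\end{equation}
The trace is connected and contains $e$, so every component of $\Tr\setminus B_{m-1}$ meets $B_{m+L}$. Therefore
\begin{equation}\label{eq:cover}
N_m\leq|\Tr\cap B_{m+L}|.
\end{equation}

\subsubsection{Intersections of Two Branching Random Walks}
Let $\tau(a,b)$ be the probability that the traces of two independent BRWs, started at $a$ and $b$, have a common vertex.

\begin{Prop}\label{prop:tau}
For all $a,b\in\Gamma$ and all finitely supported $f\geq0$,
$$
\sum_xf(x)\,\tau(a,xb)\leq C\|f\|.
$$
\end{Prop}

\begin{proof}
We first show $\tau(a,b)\leq K(a,b)$. If the traces meet, choose two particles at the same position, one from each BRW, for which the sum of the generations is minimal. Their trails $\gamma_1,\gamma_2$ then meet only at their final times. The expected number of pairs of particles with given trails is $w(\gamma_1)w(\gamma_2)$. By symmetry, this is the weight of the path $\gamma$ from $a$ to $b$ formed by $\gamma_1$ and the reversal of $\gamma_2$. The junction is visited only once by $\gamma$, and no vertex is visited both before and after it. So it belongs to the loop erasure of $\gamma$. A given $\gamma$ thus arises from at most $|\mathrm{LE}(\gamma)|$ pairs $(\gamma_1,\gamma_2)$, and the claim follows.

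Let $\lambda<R$. The number $G_2(a,xb)$ is the inner product of $G(a,\cdot)$ with the left translate of $G(b,\cdot)$ by $x$. Hence $\sum_xf(x)G_2(a,xb)\leq\|f\|I$, and Proposition \ref{prop:LE} gives
$$
\sum_xf(x)K(a,xb)\leq\frac{2\|f\|}{\mu_*^2(\lambda-1)}.
$$
By monotone convergence this holds for $\lambda=R$ as well.
\end{proof}

The next lemma is due to Hutchcroft \cite{Hut} in the case of simple random walk. We include a proof. Its second half follows his idea, while Proposition \ref{prop:tau} replaces his use of unimodularity.

\begin{Lemma}\label{lem:finite}
The traces of two independent BRWs almost surely have finitely many common vertices.
\end{Lemma}

\begin{proof}
We start with a general observation. Let $D\subset\Gamma$ be fixed. Consider a property of a particle that is determined by its position and its progeny, and that has probability at least $c>0$ at every position in $D$. Let $E$ be the event that infinitely many particles lie in $D$. We claim:
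\begin{itemize}
\item[$(*)$] Almost surely on $E$, infinitely many particles lie in $D$ and have the property.
\end{itemize}
Indeed, let $E_i$ be the event that such a particle exists in some generation $\geq i$, and let $\mathcal F_j$ be generated by the generations up to $j$. Looking at the first particle in $D$ from generation $j$ on, in breadth-first order, we get $\Prob[E_i\mid\mathcal F_j]\geq c\,\Prob[E\mid\mathcal F_j]$ for $j\geq i$. Letting $j\to\infty$, L\'evy's zero--one law shows that $E\subset E_i$ almost surely.

By irreducibility it suffices to treat two BRWs started at $e$. Let $D_1,D_2$ be their traces, and suppose that $p:=\Prob[|D_1\cap D_2|=\infty]>0$. Call a particle of the first BRW \emph{persistent} if infinitely many of its descendants lie in $D_2$. Let $U_j$ be the number of persistent particles in generation $j$. Every persistent particle has a persistent child, so $U_j$ is non-decreasing. By Proposition \ref{prop:tau},
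$$
\E U_j\leq\sum_x\lambda^j\mu^{*j}(x)\tau(e,x)\leq C(\lambda\rho)^j\leq C.
$$
So almost surely only finitely many particles have two persistent children.

For $D\subset\Gamma$, let $q_D(a)$ be the probability that a BRW started at $a$ visits infinitely many points of $D$. Call a particle $u$ of the second BRW \emph{rich} if $q_{D(u)}(S_u)\geq p/2$, where $D(u)$ is the set of positions of its descendants. The variable $q_{D(u)}(S_u)$ is at most $1$ and has mean $p$, so $u$ is rich with probability at least $p/2$. Let $D'$ be the set of positions of rich particles. Conditionally on the first BRW, $(*)$ shows that $D_1\cap D'$ is almost surely infinite if $D_1\cap D_2$ is. Here we use that every vertex carries only finitely many particles.

Now condition on the second BRW. A particle of the first BRW located in $D'$ is persistent with probability at least $p/2$. By a union bound, a given child of it is persistent with probability at least $p/(2\lambda)$. So it has two persistent children with probability at least $(1-\nu(1))(p/2\lambda)^2$. By $(*)$, with probability at least $p$ there are infinitely many particles with two persistent children. This is a contradiction.
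\end{proof}

\subsubsection{Lower Bound for the Hausdorff Dimension}
As in \cite{HL,CGM}, we embed a Galton--Watson tree in the BRW. The new difficulty is to show that its rays are not merged by the rest of the trace.

Fix $0<\eps<\omega(\lambda)$. By Theorem \ref{thm:omega} there is $\lambda'\in(1,\lambda)$ with $\omega(\lambda')>\omega(\lambda)-\eps$. Choose $\kappa$ such that $\lambda_\kappa:=\sum_{i\leq\kappa}i\nu(i)\geq\lambda'$. We have $\Prob[|X_k|\leq n]\leq|B_n|\rho^k$ and $\lambda'\rho<1$. So, for $C$ large, the terms with $k>Cn$ contribute at most $1$ to
$$
H_n(\lambda')=\sum_k(\lambda')^k\,\Prob[|X_k|\leq n].
$$
Consequently there are $k,n\geq1$, fixed from now on, with
\begin{equation}\label{eq:M}
M:=\lambda_\kappa^k\,\Prob[|X_k|\leq n]\geq e^{(\omega(\lambda)-\eps)n}>1.
\end{equation}

We define a tree $\mathcal T^*$ whose level $j$ consists of particles of generation $jk$. Its root is the initial particle. A descendant $u'$ of $u\in\mathcal T^*$, born $k$ generations later, is a child of $u$ in $\mathcal T^*$ if $|S_u^{-1}S_{u'}|\leq n$ and if each of the $k$ ancestors of $u'$, from $u$ to the parent of $u'$, has at most $\kappa$ children. Then $\mathcal T^*$ is a Galton--Watson tree with mean $M$ and bounded offspring.

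For $u\in\mathcal T^*$, let $Z(u)$ be the limit as $i\to\infty$ of $M^{-i}$ times the number of its descendants $i$ levels further down in $\mathcal T^*$. It has mean $1$ and finite variance. There is a random measure $\mathfrak m$ on the rays of $\mathcal T^*$ that gives mass $M^{-j}Z(u)$ to the rays through a vertex $u$ of level $j$. The trail of a ray $\xi$ leaves every finite set, so it determines an end $\pi(\xi)\in\partial\Tr$.

\begin{Prop}\label{prop:lower}
Almost surely on the event $\{\mathfrak m\neq0\}$, which has positive probability,
$$
\HD(\partial\Tr)\geq\frac{\log M}{n\log(1/\alpha)}.
$$
\end{Prop}

\begin{proof}
Let $\Q$ be the probability measure on pairs consisting of a BRW and a ray $\xi=(\xi_0,\xi_1,\dots)$ of $\mathcal T^*$ that is given by $d\Q=d\mathfrak m(\xi)\,d\Prob$. We use the spine decomposition of \cite{LPP}. Under $\Q$ the line of descent $\xi$ consists of i.i.d.\ blocks of $k$ generations. In each block its steps are those of the random walk conditioned on $|X_k|\leq n$, and each of its particles has $i\leq\kappa$ children with probability $i\nu(i)/\lambda_\kappa$. The children off this line make independent $\mu$-steps and start independent ordinary BRWs.

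In particular, $Y_j:=S_{\xi_j}$ is a random walk with $|Y_j|\leq jn$. Its step distribution $\sigma$ satisfies $\sigma\leq\mu^{*k}/\Prob[|X_k|\leq n]$. Since $\rho\leq1/\lambda_\kappa$, it follows that
$$
\|\sigma\|\leq1/M.
$$
Let $\mathcal C_j$ be the set of positions of those descendants of $\xi_j$ that are not proper descendants of $\xi_{j+1}$. Every edge of $\Tr$ has both endpoints in one $\mathcal C_j$. The pairs $(Y_j^{-1}Y_{j+1},Y_j^{-1}\mathcal C_j)$ are i.i.d. We extend this sequence to all $j\in\Z$, keeping $Y_0=e$.

\emph{Step 1: finitely many intersections.} The set $\mathcal C_j$ is the union of at most $k+1$ single points and at most $k\kappa$ traces of independent BRWs. Let $i<j$, and condition on these points and on the starting points of the BRWs, relative to $Y_{i+1}$ in block $i$ and relative to $Y_j$ in block $j$. The variable $Y_{i+1}^{-1}Y_j$ is independent of these data and has law $\sigma^{*(j-i-1)}$. A single point is contained in the trace of a BRW started there. So Proposition \ref{prop:tau} gives
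$$
\Q[\mathcal C_i\cap\mathcal C_j\neq\emptyset]\leq C(k+1+k\kappa)^2\,M^{-(j-i-1)}.
$$
This is summable over $i<0\leq j$. Moreover, each $\mathcal C_i\cap\mathcal C_j$ is almost surely finite by Lemma \ref{lem:finite}. Hence the set
$$
\mathcal K_j:=\Bigl(\bigcup_{i<j}\mathcal C_i\Bigr)\cap\Bigl(\bigcup_{i\geq j}\mathcal C_i\Bigr)
$$
is almost surely finite for $j=0$.

\emph{Step 2: cut levels.} Choose an integer $r$ with $\Q[\mathcal K_0\subset B_r]>0$, and call $j\geq1$ a \emph{cut level} if $\mathcal K_j\subset Y_jB_r$. By the ergodic theorem, the cut levels $j_1<j_2<\dots$ almost surely have a positive density. Thus $j_{l+1}/j_l\to1$.

Let $j$ be a cut level. The two unions in the definition of $\mathcal K_j$ are disjoint outside $B_{jn+r}$, and every edge of $\Tr$ lies in one of them. So no component of $\Tr\setminus B_{jn+r}$ meets both. The trail of $\xi$ eventually lies in the second union. The trail of any ray that does not pass through $\xi_j$ lies in the first. Therefore
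$$
\mathfrak m\bigl\{\xi':d(\pi(\xi),\pi(\xi'))\leq\alpha^{jn+r+1}\bigr\}\leq M^{-j}Z(\xi_j).
$$

\emph{Step 3: local dimension.} The $\Q$-mean of $Z(\xi_j)$ is the second moment of $Z$, which is finite and independent of $j$. By the Borel--Cantelli lemma, $Z(\xi_j)\leq j^2$ for large $j$. Together with Step 2 this gives, $\Q$-almost surely,
$$
\liminf_{m\to\infty}\frac{\log\mathfrak m\{\xi':d(\pi(\xi),\pi(\xi'))\leq\alpha^m\}}{\log\alpha^m}\geq\frac{\log M}{n\log(1/\alpha)}.
$$
So, $\Prob$-almost surely, the image of $\mathfrak m$ under $\pi$ has lower local dimension at least this value almost everywhere. The mass distribution principle finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
For a particle $u$ of generation $j$, let $\Tr_u$ be the trace of its descendants. By Lemma \ref{lem:finite}, outside a large ball $\Tr$ is the disjoint union of these finitely many graphs. Moving the centre of the balls from $S_u$ to $e$ changes $c(\cdot,\cdot)$ by at most $|S_u|$. So $\partial\Tr$ contains a bi-Lipschitz copy of each $\partial\Tr_u$.

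Given generation $j$, the graphs $S_u^{-1}\Tr_u$ are independent copies of $\Tr$, and their number tends to infinity with $j$. Hence the bound of Proposition \ref{prop:lower} holds with probability one. Using \eqref{eq:M} and letting $\eps\to0$, we obtain $\HD(\partial\Tr)\geq\omega(\lambda)/\log(1/\alpha)$. Together with \eqref{eq:cover} and \eqref{eq:upper}, this yields
\begin{align*}
\omega(\lambda)&\leq\HD(\partial\Tr)\log(1/\alpha)\leq\liminf_m\tfrac1m\log N_m\leq\liminf_m\tfrac1m\log|\Tr\cap B_m|,\\
\omega(\lambda)&\geq\limsup_m\tfrac1m\log|\Tr\cap B_m|\geq\limsup_m\tfrac1m\log N_m.
\end{align*}
So all these quantities are equal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:relhyp}}
We use three known facts. On each geodesic of the Cayley graph one can distinguish a set of \emph{transition points}, namely the vertices that are not deep inside a neighbourhood of a coset $xP_i$. This set includes the two endpoints. For suitable parameters in this definition there is a constant $D$ with the following properties.
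\begin{itemize}
\item[(T1)] Every transition point on one side of a geodesic triangle is within distance $D$ of a transition point on another side.
\item[(T2)] Two consecutive transition points of a geodesic lie within distance $D$ of a common coset $xP_i$.
\item[(T3)] If $m$ is within distance $D$ of a transition point of a geodesic from $x$ to $y$, then $G(x,y)\leq CG(x,m)G(m,y)$ for all $\lambda\in[1,R]$.
\end{itemize}
For (T1) and (T2) see \cite[Proposition 4.6 and its proof]{Sisto}. Property (T3) is the relative Ancona inequality of Dussaule and Gekhtman \cite[Theorem 3.6]{DG}, combined with \cite[Corollary 5.10]{GP}. For a hyperbolic group we take $P_1=\{e\}$.

\begin{proof}[Proof of Theorem \ref{thm:relhyp}]
The lower bound is Theorem \ref{thm:omega} (3). For the upper bound put $\mathcal P:=\bigcup_iB_DP_iB_D$. By the hypothesis and the continuity of $\omega$, we can choose $\lambda_0$ so close to $R$ that $\sum_{p\in\mathcal P}e^{-\omega(\lambda_0)|p|}<\infty$.

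Let $\lambda\in[\lambda_0,R)$ and $z\in\Gamma$. Let $e=a_0,\dots,a_l=z$ be the transition points of a geodesic from $e$ to $z$; for $z=e$ we take $a_0=a_1=e$. Given $y\in\Gamma$, choose geodesics $[e,y]$ and $[y,z]$. By (T1), there is $j$ such that $a_j$ is $D$-close to a transition point of $[e,y]$ and $a_{j+1}$ is $D$-close to one of $[y,z]$. By (T3),
$$
G(e,y)G(y,z)\leq C\,G(e,a_j)\,G(a_j,y)\,G(y,a_{j+1})\,G(a_{j+1},z).
$$
We sum over $y$ and use $G_2(a_j,a_{j+1})\leq I$. This gives
$$
G_2(e,z)\leq CI\sum_jG(e,a_j)G(a_{j+1},z).
$$
By (T2), each term corresponds to a factorization $z=apb$ with $a=a_j$, $b=a_{j+1}^{-1}z$, $p\in\mathcal P$ and $|z|=|a|+|p|+|b|$.

Let $\chi_n$ be the sum defining $\chi$, restricted to $B_n$. For $t\geq\omega(\lambda_0)$ we obtain, by \eqref{eq:deriv},
$$
\frac{\partial}{\partial\lambda}\bigl(\lambda\chi_n(\lambda,t)\bigr)\leq CI\,\bigl(\lambda\chi_n(\lambda,t)\bigr)^2.
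$$
The integral of $I$ from $\lambda$ to $R$ equals $\Delta:=RG(R)-\lambda G(\lambda)$. So, for $\omega(\lambda)<t\leq\omega(\lambda)+1$, Proposition \ref{prop:chi} yields
$$
\frac1{R\chi_n(R,t)}\geq\frac1{\lambda\chi_n(\lambda,t)}-C\Delta\geq c\bigl(t-\omega(\lambda)\bigr)-C\Delta.
$$
For $\lambda$ close to $R$ we may take $t=\omega(\lambda)+2C\Delta/c$. Then $\chi_n(R,t)$ is bounded in $n$, and so $\omega(R)-\omega(\lambda)\leq2C\Delta/c$.

Finally, $G(R)-G(\lambda)\geq p^{(2)}(e,e)(R^2-\lambda^2)$, which implies $\Delta\asymp G(R)-G(\lambda)$. The last assertion of the theorem follows from this inequality and Theorem \ref{thm:return}.
\end{proof}

\end{document}
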